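\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\epsilon}
\newcommand{\len}{\mathbf{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}

\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\inter}{int}

\newtheorem{thm}{Theorem}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{rmk}{Remark}

\title{The volume spectrum of flat surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute all the $p$-widths of every flat torus and, more generally, of every compact flat $2$-orbifold, including Klein bottles, rectangles and equilateral triangles. The widths solve an isoperimetric problem for lattice polygons, and they obey a two-term Weyl law.
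\end{abstract}

\maketitle

\section{Introduction}

The \emph{volume spectrum} of a compact Riemannian manifold $M$ is a sequence $\omega_1(M)\leq \omega_2(M)\leq\cdots$ of min-max values of the area functional, called the \emph{$p$-widths}. It was introduced by Gromov \cite{Gromov} as a nonlinear counterpart of the Laplace spectrum. It was then studied by Guth \cite{Guth}, by Marques-Neves \cite{MN}, and by Liokumovich-Marques-Neves \cite{LMN}, who showed that it satisfies a Weyl law. It is also the main tool in the proofs of Yau's conjecture on the abundance of minimal hypersurfaces \cite{IMN,Song}.\medskip

Widths are much harder to compute than eigenvalues. An upper bound only requires one good family of hypersurfaces, but a lower bound has to account for every family. Flat tori illustrate the difference. Their Laplace spectrum is read off from Fourier series, while, to our knowledge, the volume spectrum has not been determined for any of them.

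In this article, we determine the whole volume spectrum of every flat $2$-torus, and of every quotient of the plane by a cocompact discrete group of isometries.\medskip

\subsection*{Explicit widths of surfaces} The first complete computation is due to O. Chodosh and C. Mantoulidis \cite{CM}. They proved that $\omega_p(S^2)=2\pi\lfloor\sqrt p\rfloor$ for the round sphere, and deduced that the constant in the Weyl law for surfaces is $\sqrt\pi$. Their proof uses phase transitions and the work of Liu-Wei \cite{LW} on the sine-Gordon equation to realize the widths by unions of closed geodesics. It then counts such unions on nearly round ellipsoids. Complete spectra were later found for Zoll spheres, the projective plane and the hemisphere \cite{MKZoll,MKRP2,MKHemi}; see also \cite{AMN}.

In these examples all geodesics are closed, and few lengths are available. On a flat torus the number of unions of closed geodesics of length at most $L$ grows faster than any power of $L$, while the number of widths below $L$ grows quadratically. So a count of this kind does not tell which unions are selected. Outside the examples above, the results we know of concern the first few widths; see Aiex \cite{Aiex} for ellipsoids and Donato \cite{Donato} for the disc. The closest one to this article is by Chodosh and Cholsaipant \cite{CC}. They showed that the widths of a polygon are lengths of billiard trajectories, and computed $\omega_p$ for the equilateral triangle when $p\leq 4$ and for the square when $p\leq 3$.\smallskip

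\subsection*{Morse theory and the cohomological index} Our starting point is the topological argument of J. Chen and P. Gaspar \cite[Section 4]{CG} for the Allen-Cahn energy on $S^3$, recently extended to higher dimensions in \cite{Chen}. That energy is Morse-Bott at its low critical levels. They estimate the cohomological index of a set by splitting it along these levels, each piece adding a controlled amount, and they play a total that is too small against the existence of a sweepout. In \cite{CG} the widths are known beforehand, and the outcome is a gradient trajectory between two critical manifolds. We run the count in the opposite direction, in order to find the widths.

The following picture motivates the answer, although it is not used in the proof. On a flat torus, unions of closed geodesics come in families, obtained by translating each geodesic. The families which bound mod $2$ are labelled by centrally symmetric lattice polygons, whose edges are the homology classes of the geodesics. Each family should add at most $2$ to the cohomological index. Curve shortening creates no new intersections with geodesics, so it should lead from a polygon only to smaller ones, and each such step loses at least two lattice points. Hence the index reached at a polygon should be its number of lattice points.\medskip

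Let $G$ be a cocompact discrete group of isometries of $\R^2$, and let $M=\R^2/G$, with area $|M|$. Let $\Lambda\subset G$ be the lattice of translations and $\Lambda^*=\{k \mid k\cdot\Lambda\subset\Z\}$ its dual. An \emph{admissible polygon} is the convex hull $P$ of a nonempty finite subset of $\Lambda^*$ which is invariant under $k\mapsto -k$ and under the linear parts of the elements of $G$. Points and segments are allowed, and the perimeter of a segment is twice its length. We write $E(P)$ for the space of real $G$-invariant functions of the form $\sum_{k\in P\cap\Lambda^*}a_ke^{2\pi i k\cdot y}$.

\begin{mainthm}
For every compact flat orbifold $M=\R^2/G$ and every $p\geq 1$,
\[\omega_p(M)=\frac{|M|}{2}\,\min\big\{\per(P) \mid P \text{ is admissible and } \dim E(P)\geq p+1\big\}.\]
In particular, for a flat torus $\R^2/\Lambda$, the width $\omega_p$ is half of the least perimeter of a convex polygon $P=-P$ with vertices in $\Lambda$ which contains at least $p+1$ points of $\Lambda$.
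\end{mainthm}

Besides tori, this covers flat Klein bottles, cylinders and M\"obius bands with geodesic boundary, rectangles, the three triangles that tile the plane by reflections, and cone surfaces such as the regular tetrahedron. The boundary $\partial M$ is the image of the mirror lines of $G$. As usual, cycles are taken relative to it.

The formula also gives the second term in the Weyl law. Let $0=\mu_0<\mu_1\leq\cdots$ be the Laplace eigenvalues of $M$, with Neumann conditions on $\partial M$.

\begin{thm}\label{weyl}
As $p\to\infty$,
\[\omega_p(M)=\sqrt{\pi |M|\,p}-\frac{|\partial M|}{4}+o(1).\]
Moreover, $\omega_p(M)\leq \frac{|M|}{2}\sqrt{\mu_p}$ for all $p$, and the difference between the two sides tends to zero.
\end{thm}

By contrast, the remainder in the Weyl law of the round sphere oscillates and has no limit.\smallskip

The upper bound in the Main Theorem follows the method of Gromov and Guth, which combines nodal sets of polynomials with the Crofton formula. The new part is the lower bound. We do not construct a flow. Instead, we attach to a cycle the polygon to which it ought to flow, defined by counting how many times a loop in each homology class must cross it. The cycles with a given polygon play the part of the stable set of a critical manifold. For each vertex of the polygon they carry an integer height function, determined up to a constant on a connected part of the plane. Its mean value is the phase of a Fourier coefficient. This turns any sweepout into a family of nonzero trigonometric polynomials, and the index count of \cite{CG} becomes a count of dimensions.

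Several ingredients have appeared in other contexts. Polygons defined by crossing numbers, and their integrality, go back to Thurston \cite{Thurston} and Schrijver \cite{Schrijver}. They were related to coorientations of curves by Cossarini-Dehornoy \cite{CD}. Height functions whose slopes fill a Newton polygon are standard in the dimer model \cite{KOS}. Our discretization of sweepouts has the same purpose as the interpolation theorems used in \cite{MN}, and it relies on a covering trick of Kolmogorov and Ostrand \cite{Ostrand}. Finally, our formula resembles the one found by Hutchings \cite{Hutchings} for the ECH capacities of the cotangent disc bundle of a flat torus, in which the polygons need not be symmetric. We make no use of this analogy.

\subsection*{Some geometric consequences} On a flat torus the widths come in pairs, $\omega_{2j-1}=\omega_{2j}$, because a symmetric polygon contains an odd number of lattice points. For $\R^2/\Z^2$ the spectrum begins with
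\[2,\quad 2,\quad 2\sqrt2,\quad 2\sqrt2,\quad 2+\sqrt2,\quad 2+\sqrt2,\quad 4,\quad 4.\]
For the rectangle $[0,a]\times[0,b]$, consider convex polygons with vertices in $b\Z\times a\Z$ which are symmetric in both axes and contain at least $p+1$ points of this lattice in the closed first quadrant. Then $\omega_p$ is a quarter of their least perimeter. For the unit square, the spectrum begins with $1,\ \sqrt2,\ 2,\ 1+\sqrt2,\ 2\sqrt2$.

Since the constant in the Weyl law of \cite{LMN} is universal, Theorem \ref{weyl} gives a new proof that it equals $\sqrt\pi$ for surfaces. This proof uses no integrable systems and no regularity theory. By the comparison theorem of Dey \cite{Dey} (see \cite{CM} for surfaces), on tori and Klein bottles the Main Theorem also identifies the limits of the normalized Allen-Cahn min-max values of \cite{GG}.

\subsection*{Organization}
In Section \ref{sec:prelim}, we fix notation and recall the definition of the widths.

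In Section \ref{sec:trig}, we prove the upper bound and state Theorem \ref{straighten}, which compares arbitrary sweepouts with trigonometric ones. From it we deduce the Main Theorem and Theorem \ref{weyl}.

In Section \ref{sec:top}, we prove Theorem \ref{straighten}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Flat orbifolds and polygons} Throughout, $T=\R^2/\Lambda$ and $m$ is the order of the finite group $G/\Lambda$, so that $|T|=m|M|$. We regard a function on $M$ as a $G$-invariant function on $\R^2$ or on $T$. Elements of $G$ are written $g(y)=Ay+t$. The orthogonal map $A$ preserves both $\Lambda$ and $\Lambda^*$.

For a compact convex set $P\subset\R^2$, let $h_P(v)=\max_{k\in P}k\cdot v$ be its support function and $\ext P$ its set of extreme points. Cauchy's formula states that
\begin{equation}\label{cauchy}
\per(P)=\int_{S^1}h_P(v)\,dv .
\end{equation}
In particular, perimeter is monotone under inclusion. A symmetric $P$ lies in the closed disc of radius $\per(P)/4$ about the origin. Hence only finitely many admissible polygons have perimeter below a given bound.

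For $R\geq0$, let $P_R=\conv\{k\in\Lambda^*\mid |k|\leq R\}$. This is an admissible polygon, and $E(P_R)$ is the sum of the eigenspaces of $M$ with eigenvalue at most $4\pi^2R^2$. Thus the minimum
\[\ell_p=\min\{\per(P)\mid P \text{ admissible},\ \dim E(P)\geq p+1\}\]
is well defined.

\subsection{Min-max theory for the length functional} Let $\cS$ be the set of $G$-invariant functions $u\in BV(T;\{\pm1\})$, with the $L^1$ topology. The \emph{length} of $u\in\cS$ is
\[\len(u)=\frac{1}{2m}|Du|(T),\]
which is the perimeter of $\{u=1\}$ in the interior of $M$. The quotient of $\cS$ by $u\mapsto-u$ is the space of relative mod $2$ one-cycles in $M$ that bound, with the flat topology, and $\len$ is the mass.

Let $X\subset\R^d$ be a finite simplicial complex, and let $\tilde X\to X$ be a double cover. We write its deck transformation as $x\mapsto-x$, and its characteristic class as $\xi\in H^1(X;\Z_2)$. The \emph{cohomological index} of $\tilde X$ is
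\[\ind_{\Z_2}(\tilde X)=\sup\{j\in\N\mid \xi^{j-1}\neq0\}.\]
For example, $\ind_{\Z_2}(S^p)=p+1$.

\begin{defi}
A \emph{$p$-sweepout} of $M$ is an odd continuous map $x\in\tilde X\mapsto u_x\in\cS$, for some $\tilde X$ as above with $\ind_{\Z_2}(\tilde X)\geq p+1$. The \emph{$p$-width} $\omega_p(M)$ is the infimum of $\sup_x\len(u_x)$ over all $p$-sweepouts.
\end{defi}

\begin{rmk}
In \cite{MN,LMN}, sweepouts are also required to have \emph{no concentration of mass}. This means that the length of $u_x$ in a disc of radius $r$ tends to zero with $r$, uniformly in $x$ and in the center. Our lower bound does not use this condition, and the sweepouts that give our upper bound satisfy it. So the results hold with either definition.
\end{rmk}

\begin{lem}\label{lem:index}
Let $V_1,\ldots,V_s$ be subspaces of dimension at most $p$ in a finite-dimensional real vector space $V$. If there is an odd continuous map $\tilde X\to(V_1\cup\cdots\cup V_s)\setminus\{0\}$, then $\ind_{\Z_2}(\tilde X)\leq p$.
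\end{lem}

\begin{proof}
A generic linear map $V\to\R^p$ is injective on every $V_i$. Composing with it and normalizing, we get an odd map $\tilde X\to S^{p-1}$. Then $\xi$ is pulled back from $\R P^{p-1}$, so $\xi^p=0$.
\end{proof}

\subsection{Slicing by closed geodesics} For a primitive vector $\lambda\in\Lambda$ and $y\in T$, let $\gamma_{y,\lambda}$ be the closed geodesic $s\in[0,1]\mapsto y+s\lambda$. Given a measurable $u\colon T\to\{\pm1\}$, let $n_u(y,\lambda)$ be the essential number of sign changes of $u$ along $\gamma_{y,\lambda}$. The slicing theorem for $BV$ functions \cite[Section 3.11]{AFP} gives
\begin{equation}\label{slice}
|D_\lambda u|(T)=2\int_T n_u(y,\lambda)\,dy .
\end{equation}
The function $u$ is in $BV$ as soon as this is finite for two independent vectors $\lambda$. In that case $v\mapsto|D_vu|(T)$ is a seminorm on $\R^2$, and
\begin{equation}\label{crofton}
\int_{S^1}|D_vu|(T)\,dv=4|Du|(T).
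\end{equation}
We will also use the following fact. The points $y\in T$ for which $\gamma_{y,\lambda}$ meets a given disc of radius $r$ form a set of area at most $2r|\lambda|$.

\section{Sweepouts by trigonometric polynomials}\label{sec:trig}

We begin with the families that turn out to be optimal.

\begin{prop}\label{upper}
Let $P$ be an admissible polygon. Then $f\mapsto\sgn f$ is an odd continuous map from $E(P)\setminus\{0\}$ to $\cS$ with no concentration of mass, and
\[\len(\sgn f)\leq\frac{|M|}{2}\per(P).\]
\end{prop}

\begin{proof}
The zero set of $f$ has measure zero, so continuity in $L^1$ follows from dominated convergence. Let $u=\sgn f$, and let $\lambda\in\Lambda$ be primitive. The function $s\mapsto f(y+s\lambda)$ is a $1$-periodic trigonometric polynomial of degree at most $h_P(\lambda)$. Hence $n_u(y,\lambda)\leq2h_P(\lambda)$. By \eqref{slice}, $u$ is in $BV$ and
\[|D_vu|(T)\leq4|T|\,h_P(v)\]
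for $v=\lambda$. By homogeneity and continuity, this holds for all $v\in\R^2$. Integrating over $S^1$ and using \eqref{cauchy} and \eqref{crofton}, we get $|Du|(T)\leq|T|\per(P)$, which is the stated bound.

Slicing inside a disc $B$ of radius $r$ gives $|D_\lambda u|(B)\leq 8r|\lambda|h_P(\lambda)$ in the same way. Applied to a basis of $\Lambda$, this shows that mass does not concentrate.
\end{proof}

The Main Theorem rests on the following converse.

\begin{thm}\label{straighten}
Let $x\in\tilde X\mapsto u_x\in\cS$ be odd and continuous, with $\len(u_x)\leq\frac{|M|}{2}\ell$ for all $x$. Then there is an odd continuous map
\[F\colon\tilde X\longrightarrow\bigcup_{\per(P)\leq\ell}E(P)\setminus\{0\},\]
where the union is taken over admissible polygons.
\end{thm}

\noindent The proof of Theorem \ref{straighten} occupies Section \ref{sec:top}. We assume it for the rest of this section.

\begin{proof}[Proof of the Main Theorem]
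Let $P$ be an admissible polygon with $\per(P)=\ell_p$ and $\dim E(P)\geq p+1$. By Proposition \ref{upper}, the unit sphere of a $(p+1)$-dimensional subspace of $E(P)$ yields a $p$-sweepout. Hence $\omega_p(M)\leq\frac{|M|}{2}\ell_p$.

Suppose the inequality is strict. Then there are $\ell<\ell_p$ and a $p$-sweepout with $\len(u_x)\leq\frac{|M|}{2}\ell$. There are finitely many admissible polygons with $\per(P)\leq\ell$, and each has $\dim E(P)\leq p$ by the definition of $\ell_p$. Theorem \ref{straighten} and Lemma \ref{lem:index} give $\ind_{\Z_2}(\tilde X)\leq p$, which is impossible for a $p$-sweepout.

If $G=\Lambda$, then $\dim E(P)$ is the number of points of $P\cap\Lambda^*$. A rotation by $\pi/2$ followed by the dilation of ratio $|T|$ maps $\Lambda^*$ onto $\Lambda$. This gives the statement for tori.
\end{proof}

\subsection{The second term in the Weyl law} We write $\#P$ for the number of points of $P\cap\Lambda^*$, and $|P|$ for the area of $P$.

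\begin{lem}\label{lem:dim}
\begin{enumerate}
\item[(i)] If $P$ is admissible and lies in the disc of radius $R\geq1$ about the origin, then $\dim E(P)=|M||P|+O(R)$.
\item[(ii)] Suppose that $Q_j$ are admissible, $R_j\to\infty$, and $Q_j/R_j$ converges to the closed unit disc in the Hausdorff distance. Then
\[\dim E(Q_j)=\frac{\#Q_j}{m}+\frac{|\partial M|}{2}R_j+o(R_j)\qquad\text{and}\qquad \#Q_j=|T||Q_j|+o(R_j).\]
\end{enumerate}
\end{lem}

\begin{proof}
The group $G/\Lambda$ acts on the trigonometric polynomials with frequencies in $P$. The dimension of $E(P)$ is the average of the traces of its elements. The trace of $g(y)=Ay+t$ is the sum of $e^{2\pi ik\cdot t}$ over the points $k\in P\cap\Lambda^*$ with $Ak=k$. It equals $\#P$ for the identity, equals $1$ if $A$ is a nontrivial rotation, and is $O(R)$ if $A$ is a reflection. By Pick's formula, $\#P-|T||P|$ is at most the number of lattice points on $\partial P$, plus one, and it is nonnegative. This proves (i).

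In case (ii), fix $K>0$. The edges of $Q_j$ whose primitive vector is longer than $K$ contain $O(R_j/K)$ lattice points in total. The other edges have finitely many directions, and each has length $o(R_j)$ because the disc is strictly convex. Since $K$ is arbitrary, $\partial Q_j$ contains $o(R_j)$ lattice points. This gives the second formula.

Now let $A$ be a reflection. Its axis meets $\Lambda^*$ in $\Z k_0$, for some primitive $k_0$. The trace of $g$ is $2R_j/|k_0|+o(R_j)$ if $k_0\cdot t\in\Z$, and it is bounded otherwise. On the other hand, $y\in T$ is fixed by $g$ exactly when $y-Ay\in t+\Lambda$. The vectors $y-Ay$ fill the line $k_0^\perp$, and $k_0\cdot\Lambda=\Z$. So fixed points exist exactly when $k_0\cdot t\in\Z$.

In that case, since $\Lambda\cap k_0^\perp$ is generated by a vector of length $|T||k_0|$, the fixed set lifts to parallel lines spaced by $|T||k_0|/2$. Its length in $T$ is therefore $2/|k_0|$. In both cases, the trace of $g$ is $R_j$ times the length of its fixed set, up to $o(R_j)$. These lengths add up to $m|\partial M|/2$, and the first formula follows.
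\end{proof}

\begin{proof}[Proof of Theorem \ref{weyl}]
Let
\[\beta=\frac{|\partial M|}{4\pi|M|}\qquad\text{and}\qquad r_p=\sqrt{\frac{p}{\pi|M|}}-\beta,\]
so that the claimed expansion is $\omega_p=\pi|M|r_p+o(1)$.

The classical estimate for lattice points in a disc \cite{Kratzel} is $\#P_R=\pi|T|R^2+O(R^{2/3})$. By Lemma \ref{lem:dim}(ii),
\[\dim E(P_R)=\pi|M|(R+\beta)^2+o(R).\]
Thus, for any $\e>0$ and all large $p$, we have $\dim E(P_{r_p+\e})\geq p+1$, that is, $\sqrt{\mu_p}\leq2\pi(r_p+\e)$. For every $p$, the polygon $P_R$ with $R=\sqrt{\mu_p}/2\pi$ satisfies $\dim E(P_R)\geq p+1$ and $\per(P_R)\leq2\pi R$. Hence
\begin{equation}\label{sandwich}
\omega_p\leq\frac{|M|}{2}\sqrt{\mu_p}\leq\pi|M|r_p+o(1).
\end{equation}

For the reverse inequality, let $Q_p$ be a minimizing polygon in the Main Theorem and let $R_p=\per(Q_p)/2\pi$. Then $\omega_p=\pi|M|R_p$ and $R_p\to\infty$. By Lemma \ref{lem:dim}(i) and \eqref{sandwich},
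\[|M||Q_p|\geq p-O(R_p)\geq\pi|M|R_p^2-O(R_p).\]
So every subsequential Hausdorff limit of $Q_p/R_p$ is a symmetric convex set with perimeter $2\pi$ and area at least $\pi$. It must be the unit disc. Lemma \ref{lem:dim}(ii) and the isoperimetric inequality $|Q_p|\leq\pi R_p^2$ now give
\[p+1\leq\dim E(Q_p)\leq\pi|M|(R_p+\beta)^2+o(R_p).\]
Therefore $R_p\geq r_p-o(1)$. Together with \eqref{sandwich}, this proves both statements.
\end{proof}

\section{Topological argument}\label{sec:top}

In this section we prove Theorem \ref{straighten}. We first replace a sweepout by finitely many polygonal pictures, each left undecided on a small set. We then associate a polygon and a collection of phases to each picture, and assemble them into the map $F$.

\begin{defi}
A \emph{tiling} is a locally finite, $G$-invariant decomposition of $\R^2$ into convex polygons with disjoint interiors. A \emph{coloring} is a $G$-invariant map $c$ from the set of tiles to $\{-1,0,1\}$. Tiles with $c=0$ are \emph{blank}, and the others are \emph{colored}. The \emph{interface} $S(c)\subset T$ is the union of the segments along which a tile of color $1$ meets a tile of color $-1$. We write $c\preceq c'$ if $c'$ agrees with $c$ on every tile colored by $c$.
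\end{defi}

\subsection{From sweepouts to colorings}

\begin{prop}\label{discretize}
Let $X\subset\R^d$, and let $x\in\tilde X\mapsto u_x\in\cS$ be odd and continuous, with $|Du_x|(T)\leq K$. For every $\delta>0$ there are a tiling and colorings $c_x$ of it, for $x\in\tilde X$, such that:
\begin{enumerate}
\item[(a)] $c_{-x}=-c_x$;
\item[(b)] every $x$ has a neighborhood in which $c_{x'}\succeq c_x$;
\item[(c)] the blank tiles of $c_x$ are covered in $T$ by $md$ discs of radius $\delta$;
\item[(d)] $2\cH^1(S(c_x))\leq K+\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cN\subset\R^2$ be a $\delta$-dense union of finitely many orbits $Ga_1,\ldots,Ga_N$ of points with trivial stabilizer. The Voronoi cells $Q_a$, for $a\in\cN$, are convex polygons. Each lies in the closed disc of radius $\delta$ about $a$, and $G$ permutes them freely. Fix $\eta\in(0,1)$ with $K/(1-\eta)\leq K+\delta/2$.\medskip

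\noindent\emph{Step 1: local energies.} Let $\tau_a(y)=(1-\eta)y+\eta a$. If $e=Q_a\cap Q_{a'}$ is an edge, then $a'-a$ is perpendicular to $e$. So the segments from $\tau_a(y)$ to $\tau_{a'}(y)$, for $y\in e$, fill a rectangle $R_e$, and they are perpendicular to its side $\tau_a(e)$.

The sets $\tau_a(Q_a)$ and $R_e$ have pairwise disjoint interiors. Indeed, each of their points has the form $(1-\eta)y+\eta q$, where $q$ is in the convex hull of the points of $\cN$ nearest to $y$. Any two such pairs satisfy $(y-y')\cdot(q-q')\geq0$. So two pairs that represent the same point have $y=y'$. For an interior point of $\tau_a(Q_a)$ or $R_e$, the point $y$ is interior to $Q_a$ or to $e$, respectively, and disjointness follows.

For $u\in L^1(T)$ and almost every $y\in e$, let $\bar u(y)$ be the mean value of $u$ on the segment from $\tau_a(y)$ to $\tau_{a'}(y)$. This defines $\bar u$ on all edges. Call a function with values $\pm1$ \emph{polygonal} if it is locally constant outside finitely many segments. For polygonal $\psi\colon Q_a\to\{\pm1\}$, set
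\[J_a(\psi,u)=|D\psi|(\inter Q_a)+\int_{\partial Q_a}|\psi-\bar u|\,d\cH^1,\qquad I_a(u)=\inf_\psi J_a(\psi,u).\]
By Fubini's theorem, there is a constant $C$ such that $J_a(\psi,\cdot)$ and $I_a$ are $C$-Lipschitz on $L^1(T)$, for all $a$ and $\psi$. Also, $J_a(-\psi,-u)=J_a(\psi,u)$.\medskip

\noindent\textbf{Claim.} For every $u\in BV(T;\{\pm1\})$, we have $\sum_{a\in\cN/\Lambda}I_a(u)\leq|Du|(T)/(1-\eta)$.\medskip

\noindent\emph{Proof of the claim.} Sets of finite perimeter can be approximated in $L^1$ by polygonal sets, with convergence of the perimeters \cite[Chapter 13]{Maggi}. Since $I_a$ is continuous, we may assume that $u$ is polygonal. After a small translation, we may also assume that its jump set meets the boundary of each $\tau_a(Q_a)$ in a finite set. Take $\psi_a=u\circ\tau_a$. Then
\[|D\psi_a|(\inter Q_a)=\frac{|Du|(\inter\tau_a(Q_a))}{1-\eta}.\]
For almost every $y\in e=Q_a\cap Q_{a'}$, the sum $|\psi_a(y)-\bar u(y)|+|\psi_{a'}(y)-\bar u(y)|$ is at most the variation of $u$ on the segment from $\tau_a(y)$ to $\tau_{a'}(y)$. This is clear if $\bar u(y)$ is replaced by a value of $u$ on that segment, and it follows for the mean value by convexity. Integrating over $e$, we obtain
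\[\int_e\big(|\psi_a-\bar u|+|\psi_{a'}-\bar u|\big)\,d\cH^1\leq\frac{|Du|(\inter R_e)}{1-\eta}.\]
The claim follows by summing over the cells and edges in $T$. \hfill\qed\medskip

\noindent\emph{Step 2: choosing one cell at a time.} Fix $\theta>0$ with $mN(1+2C)\theta\leq\delta/2$. For $\rho>0$ and $j=1,\ldots,N$, let $\mathcal G_j$ be the family of open cubes in $\R^d$ cut out by the hyperplanes on which some coordinate belongs to $\rho(\Z+j/N)$. A real number belongs to $\rho(\Z+j/N)$ for at most one $j$. So each point of $\R^d$ lies in a cube of $\mathcal G_j$ for all but at most $d$ values of $j$.

By compactness, we can take $\rho$ so small that the following holds for every cube $U\in\mathcal G_j$ that meets $X$. The preimage of $U\cap X$ in $\tilde X$ is the disjoint union of two open sets $\tilde U$ and $-\tilde U$, and $\|u_x-u_{x'}\|_{L^1}\leq\theta$ for $x,x'\in\tilde U$. Pick $z\in\tilde U$ and a polygonal $\psi$ on $Q_{a_j}$ with
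\[J_{a_j}(\psi,u_z)\leq I_{a_j}(u_z)+\theta.\]
Assign $\psi$ to $\tilde U$, and $-\psi$ to $-\tilde U$.

Given $x\in\tilde X$, we define $c_x$ on $Q_{a_j}$ as follows. If $x$ lies over a cube of $\mathcal G_j$, then $c_x$ is the function assigned to the set $\pm\tilde U$ that contains $x$. Otherwise $c_x=0$ on $Q_{a_j}$. We extend $c_x$ to the plane by $G$-invariance. Only finitely many polygonal functions were chosen. Cutting each $Q_{a_j}$ along the lines that contain their jump segments, and moving the pieces by $G$, we obtain a tiling of which every $c_x$ is a coloring.

Properties (a) and (b) hold by construction. At most $d$ orbits of cells are blank, and each orbit has $m$ cells in $T$, which gives (c). Since $u_x$ is $G$-invariant, every cell $Q_a$ that is not blank satisfies
\[J_a(c_x|_{Q_a},u_x)\leq I_a(u_x)+(1+2C)\theta.\]
On an edge between two such cells, the jump of $c_x$ is at most the sum of the distances from its two traces to $\bar u_x$. Therefore $2\cH^1(S(c_x))$ is at most the sum of $J_a(c_x|_{Q_a},u_x)$ over these cells. By the Claim, this sum is at most $K/(1-\eta)+mN(1+2C)\theta\leq K+\delta$, which proves (d).
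\end{proof}

\subsection{The crossing polygon} Fix a tiling. Its \emph{dual graph} has a vertex at the centroid of each tile. Two vertices are joined when their tiles share a segment, and we draw this edge as two straight pieces through the midpoint of the shared segment. The result is a $G$-invariant graph embedded in $\R^2$, with finitely many vertices modulo $\Lambda$. We regard colorings as functions on its vertices.

Let $c$ be a coloring. For adjacent colored vertices $v$ and $v'$, set $w(v,v')=1$ if their colors differ, and $w(v,v')=0$ otherwise. A \emph{loop} of $c$ is a walk $\gamma=(v_0,\ldots,v_q)$ through colored vertices such that $v_q-v_0\in\Lambda$. Its \emph{period} is $\lambda(\gamma)=v_q-v_0$, and its \emph{weight} is $w(\gamma)=\sum_iw(v_{i-1},v_i)$.

\begin{defi}
The coloring $c$ is \emph{spanning} if it has two loops with linearly independent periods. Its \emph{crossing polygon} is then
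\[P(c)=\{k\in\R^2\mid 2k\cdot\lambda(\gamma)\leq w(\gamma)\ \text{for every loop }\gamma\text{ of }c\}.\]
\end{defi}

If two of $v_0,\ldots,v_{q-1}$ are congruent modulo $\Lambda$, then $\gamma$ splits into two shorter loops, whose periods and weights add up to those of $\gamma$. Hence finitely many of the inequalities suffice to define $P(c)$. Since loops can be reversed and moved by $G$, the set $P(c)$ is invariant under $k\mapsto-k$ and under the linear parts of $G$. It contains the origin, and it is bounded because $c$ is spanning. So $P(c)$ is a compact convex polygon, possibly a segment or a point. Moreover,
\begin{equation}\label{monotone}
P(-c)=P(c),\qquad\text{and}\qquad c\preceq c'\ \Longrightarrow\ c'\text{ is spanning and }P(c')\subset P(c).
\end{equation}

The next lemma compares the perimeter of the polygon with the length of the interface.

\begin{lem}\label{lem:perimeter}
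Given $\kappa>0$ and $q\in\N$, there is $\delta_0>0$ with the following property. Let $c$ be a coloring of any tiling, whose blank tiles are covered in $T$ by $q$ discs of radius $\delta_0$. Then $c$ is spanning, and
\[\per(P(c))\leq(2+\kappa)\frac{\cH^1(S(c))}{|T|}.\]
\end{lem}

\begin{proof}
Write $P=P(c)$, $S=S(c)$ and $L=\cH^1(S)/|T|$. Let $\nu$ be a unit normal to $S$, and define
\[h(v)=\frac{1}{2|T|}\int_S|\nu\cdot v|\,d\cH^1.\]
The function $h$ is Lipschitz with constant $L/2$, and $\int_{S^1}h=2L$.

Let $\theta\in(0,1)$. Fix finitely many primitive vectors of $\Lambda$ whose directions cut $S^1$ into arcs of length less than $\theta$. Choose $\delta_0$ so that $2q\delta_0|\lambda|\leq\theta|T|$ for each of these vectors $\lambda$. Then the points $y\in T$ for which $\gamma_{y,\lambda}$ misses all blank tiles have area at least $(1-\theta)|T|$.

For almost every such $y$, the geodesic also misses the corners of the tiles. The tiles it visits then form a loop of $c$ with period $\lambda$, whose weight is the number of times the geodesic crosses $S$. The mean of this crossing number over all $y\in T$ is $2h(\lambda)$. Hence $c$ has a loop with period $\lambda$ and weight at most $2h(\lambda)/(1-\theta)$. It follows that $c$ is spanning and that $h_P(\lambda)\leq h(\lambda)/(1-\theta)$.

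Any $v\in S^1$ can be written as $\alpha_1v_1+\alpha_2v_2$, where $v_1,v_2\in S^1$ are consecutive chosen directions, $|v-v_i|\leq\theta$, $\alpha_i\geq0$, and $\alpha_1+\alpha_2\leq1/\cos(\theta/2)$. By the convexity of $h_P$,
\[h_P(v)\leq\frac{\alpha_1h(v_1)+\alpha_2h(v_2)}{1-\theta}\leq\frac{h(v)+\theta L/2}{(1-\theta)\cos(\theta/2)}.\]
By \eqref{cauchy}, we get
\[\per(P)\leq\frac{(2+\pi\theta)L}{(1-\theta)\cos(\theta/2)}.\]
It remains to choose $\theta$ small in terms of $\kappa$.
\end{proof}

\subsection{Height functions} Let $c$ be spanning and let $k\in\ext P(c)$. A loop $\gamma$ is \emph{tight} if $2k\cdot\lambda(\gamma)=w(\gamma)$. Repeating a tight loop of nonzero period in both directions produces an oriented bi-infinite walk, which we call a \emph{tight line}. The \emph{core} $C(c,k)$ is the set of vertices that lie on tight lines. It is invariant under $\Lambda$.

Let $H(c,k)$ be the set of functions $b\colon C(c,k)\to\Z$ such that
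\[(-1)^{b(v)}=c(v)\qquad\text{and}\qquad b(v')-b(v)=w(v,v')\]
for every $v\in C(c,k)$ and every step $v\to v'$ of a tight line.

\begin{lem}\label{lem:height}
The set $H(c,k)$ is nonempty, and any two of its elements differ by an even constant. For $b\in H(c,k)$, the function $b(v)-2k\cdot v$ is $\Lambda$-periodic. Moreover, $k\in\Lambda^*$, so $P(c)$ is an admissible polygon.
\end{lem}

\begin{proof}
We first show that the union of the tight lines is connected. The point $k$ is an extreme point of a set defined by finitely many linear inequalities. So the inequalities that are equalities at $k$ span $\R^2$, and there are tight lines $\gamma_1$ and $\gamma_2$ with independent periods.

Any two tight lines with independent periods intersect. Indeed, each stays within bounded distance of a straight line and runs to both of its ends. So in a large parallelogram, one of them joins a pair of opposite sides and the other joins the remaining pair. Since the dual graph is embedded, they have a vertex in common. Thus $\gamma_1$ meets $\gamma_2$, and every tight line meets $\gamma_1$ or $\gamma_2$. This proves connectedness, and it shows that two elements of $H(c,k)$ differ by a constant, which must be even.

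For existence, give each step $v\to v'$ between colored vertices the cost $w(v,v')-2k\cdot(v'-v)$. This cost is $\Lambda$-periodic. Every loop has nonnegative total cost, because $k\in P(c)$. Let $\varphi(v)$ be the least total cost of a walk through colored vertices that ends at $v$, the trivial walk being allowed. Removing a loop from a walk does not increase its cost, so $\varphi$ is finite. It is also $\Lambda$-periodic. The function $b(v)=\varphi(v)+2k\cdot v$ satisfies
\[b(v')-b(v)\leq w(v,v')\]
for every step. Along a tight loop the two sides have the same sum, so equality holds at each step.

Add a constant to $b$ so that, at one vertex of the core, $b$ is an integer and $(-1)^b=c$. Along a tight line, $b$ changes by $1$ when the color changes and is constant otherwise. By connectedness, the restriction of $b$ to the core belongs to $H(c,k)$. It satisfies the periodicity statement, and hence so does every element of $H(c,k)$.

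Finally, let $v\in C(c,k)$ and $\lambda\in\Lambda$. The vertices $v$ and $v+\lambda$ have the same color, so $2k\cdot\lambda=b(v+\lambda)-b(v)$ is even. Therefore $k\in\Lambda^*$.
\end{proof}

\begin{rmk}
The connectedness of the core is where we use that $M$ has dimension two. In a $3$-torus, both colors can form connected triply periodic regions.
\end{rmk}

We define the \emph{phase} $\phi(b)\in\R$ of $b\in H(c,k)$ as the mean value of $b(v)-2k\cdot v$ over the finite set $C(c,k)/\Lambda$.

\begin{lem}\label{lem:natural}
Let $c$ be spanning, and let $k\in\ext P(c)$.
\begin{enumerate}
\item[(i)] If $c\preceq c'$ and $P(c')=P(c)$, then $C(c,k)\subset C(c',k)$, and restriction is a bijection $H(c',k)\to H(c,k)$.
\item[(ii)] Let $b\in H(c,k)$, and let $g(y)=Ay+t$ belong to $G$. Then
\[b+1\in H(-c,k),\qquad -b\in H(c,-k),\qquad b\circ g^{-1}\in H(c,Ak).\]
Their phases are $\phi(b)+1$, $-\phi(b)$ and $\phi(b)-2Ak\cdot t$, respectively. These three operations commute with the restriction in (i).
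\end{enumerate}
\end{lem}

\begin{proof}
In (i), every tight line of $c$ is a tight line of $c'$. So restriction maps $H(c',k)$ to $H(c,k)$. It commutes with the addition of even constants, and is therefore a bijection by Lemma \ref{lem:height}.

In (ii), the colorings $c$ and $-c$ have the same tight lines. Reversing a tight line for $k$ gives a tight line for $-k$. The isometry $g$ maps a loop of period $\lambda$ to a loop of period $A\lambda$ with the same weight, so it maps tight lines for $k$ to tight lines for $Ak$. The formulas for the phases follow from the definition, using $Ak\cdot g(v)=k\cdot v+Ak\cdot t$ in the last case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{straighten}]
The hypothesis says that $|Du_x|(T)\leq|T|\ell$. Choose $\ell'>\ell$ such that no admissible polygon has perimeter in $(\ell,\ell']$. Choose $\kappa>0$ with $(1+\kappa/2)\ell<\ell'$, and let $\delta_0$ be given by Lemma \ref{lem:perimeter} for $q=md$. We apply Proposition \ref{discretize} with $K=|T|\ell$ and with $\delta\leq\delta_0$ so small that $(1+\kappa/2)(\ell+\delta/|T|)\leq\ell'$. Then every $c_x$ is spanning, and $\per(P(c_x))\leq\ell'$. By Lemma \ref{lem:height}, the polygon $P(c_x)$ is admissible, so in fact $\per(P(c_x))\leq\ell$.\medskip

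\noindent\emph{Step 1: a polygon for each simplex.} By property (b), the sets $\{x'\mid c_{x'}\succeq c_x\}$ form an open cover of $\tilde X$. Subdivide $X$ so finely that each closed simplex of the lifted triangulation of $\tilde X$ lies in one of these sets. For a closed simplex $\sigma$ of $\tilde X$, define a coloring $c_\sigma$ as follows. A tile has color $\pm1$ if it has that color in $c_{x'}$ for every $x'\in\sigma$, and it is blank otherwise.

Then $c_\sigma\succeq c_x$ for some $x$. By \eqref{monotone} and Lemma \ref{lem:height}, $c_\sigma$ is spanning and $P_\sigma=P(c_\sigma)$ is an admissible polygon of perimeter at most $\ell$. Furthermore, $c_{-\sigma}=-c_\sigma$, and
\[\sigma'\subset\sigma\quad\Longrightarrow\quad c_{\sigma'}\succeq c_\sigma\ \text{ and }\ P_{\sigma'}\subset P_\sigma .\]

\noindent\emph{Step 2: definition of $F$.} A closed simplex of the barycentric subdivision of $\tilde X$ corresponds to a chain $\sigma_0\subset\cdots\subset\sigma_r$. Let $x$ be a point of it, with barycentric coordinates $s_0,\ldots,s_r$. For each polygon $P$ in the nested sequence $P_{\sigma_0}\subset\cdots\subset P_{\sigma_r}$, set
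\[I(P)=\{i\mid P_{\sigma_i}=P\}\qquad\text{and}\qquad s_P=\sum_{i\in I(P)}s_i .\]
Let $k\in\ext P$. By Lemma \ref{lem:natural}(i), we can choose $b_i\in H(c_{\sigma_i},k)$, for $i\in I(P)$, such that $b_j$ is the restriction of $b_i$ whenever $i<j$. By Lemma \ref{lem:height}, this choice is unique up to adding the same even constant to every $b_i$. So, when $s_P>0$, the number
\[\phi_{P,k}(x)=\frac{1}{s_P}\sum_{i\in I(P)}s_i\,\phi(b_i)\]
is well defined modulo $2$. We define
\begin{equation}\label{defF}
F(x)(y)=\sum_{P:\ s_P>0}s_P\sum_{k\in\ext P}\exp\Big(\pi i\big(2k\cdot y+\phi_{P,k}(x)\big)\Big),\qquad y\in\R^2.
\end{equation}

This expression is continuous on the closed simplex, since the term corresponding to $P$ tends to zero with $s_P$. It does not change if we delete from the chain an index with $s_i=0$, because the remaining $b_i$ are still restrictions of one another. Hence the definitions agree on common faces, and $F$ is continuous on $\tilde X$.\medskip

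\noindent\emph{Step 3: properties of $F$.} By Lemma \ref{lem:natural}(ii), the following identities hold modulo $2$, for every $g(y)=Ay+t$ in $G$:
\[\phi_{P,k}(-x)=\phi_{P,k}(x)+1,\qquad\phi_{P,-k}(x)=-\phi_{P,k}(x),\qquad\phi_{P,Ak}(x)=\phi_{P,k}(x)-2Ak\cdot t.\]
The first shows that $F$ is odd, and the second that $F(x)$ is real valued. The third shows that composition with $g^{-1}$ takes the term of \eqref{defF} indexed by $(P,k)$ to the term indexed by $(P,Ak)$. So $F(x)$ is $G$-invariant. All its frequencies lie in $P_{\sigma_r}\cap\Lambda^*$. Thus $F(x)\in E(P_{\sigma_r})$, and $\per(P_{\sigma_r})\leq\ell$.

It remains to show that $F(x)\neq0$. Let $P$ be the largest polygon with $s_P>0$. The other polygons that occur in \eqref{defF}, if there are any, all lie in a single convex proper subset of $P$. So some extreme point $k$ of $P$ belongs to none of them. The Fourier coefficient of $F(x)$ at $k$ then has modulus $s_P>0$. This completes the proof.
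\end{proof}

\begin{thebibliography}{99}

\bibitem{Aiex} N.~S. Aiex, \emph{The width of ellipsoids}, Comm. Anal. Geom. 27 (2019), 251--285.

\bibitem{AFP} L.~Ambrosio, N.~Fusco and D.~Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{AMN} L.~Ambrozio, F.~C. Marques and A.~Neves, \emph{Rigidity theorems for the area widths of Riemannian manifolds}, preprint, 2024.

\bibitem{Chen} J.~Chen, \emph{Allen--Cahn and mean curvature flows from Clifford hypersurfaces to equators}, arXiv:2610.20453.

\bibitem{CG} J.~Chen and P.~Gaspar, \emph{Morse theory for the Allen-Cahn functional}, arXiv:2310.17096.

\bibitem{CC} O.~Chodosh and S.~Cholsaipant, \emph{The $p$-widths of a polygon}, preprint, 2025.

\bibitem{CM} O.~Chodosh and C.~Mantoulidis, \emph{The $p$-widths of a surface}, Publ. Math. Inst. Hautes \'Etudes Sci. 137 (2023), 245--342.

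\bibitem{CD} M.~Cossarini and P.~Dehornoy, \emph{Intersection norms on surfaces and Birkhoff cross sections}, preprint, 2016.

\bibitem{Dey} A.~Dey, \emph{A comparison of the Almgren-Pitts and the Allen-Cahn min-max theory}, Geom. Funct. Anal. 32 (2022), 980--1040.

\bibitem{Donato} S.~Donato, \emph{The first $p$-widths of the unit disk}, J. Geom. Anal. 32 (2022).

\bibitem{GG} P.~Gaspar and M.~A.~M. Guaraco, \emph{The Allen-Cahn equation on closed manifolds}, Calc. Var. Partial Differential Equations 57 (2018).

\bibitem{Gromov} M.~Gromov, \emph{Dimension, nonlinear spectra and width}, in Geometric aspects of functional analysis, Lecture Notes in Math. 1317, Springer, 1988, 132--184.

\bibitem{Guth} L.~Guth, \emph{Minimax problems related to cup powers and Steenrod squares}, Geom. Funct. Anal. 18 (2009), 1917--1987.

\bibitem{Hutchings} M.~Hutchings, \emph{Quantitative embedded contact homology}, J. Differential Geom. 88 (2011), 231--266.

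\bibitem{IMN} K.~Irie, F.~C. Marques and A.~Neves, \emph{Density of minimal hypersurfaces for generic metrics}, Ann. of Math. 187 (2018), 963--972.

\bibitem{KOS} R.~Kenyon, A.~Okounkov and S.~Sheffield, \emph{Dimers and amoebae}, Ann. of Math. 163 (2006), 1019--1056.

\bibitem{Kratzel} E.~Kr\"atzel, \emph{Lattice points}, Kluwer, 1988.

\bibitem{LMN} Y.~Liokumovich, F.~C. Marques and A.~Neves, \emph{Weyl law for the volume spectrum}, Ann. of Math. 187 (2018), 933--961.

\bibitem{LW} Y.~Liu and J.~Wei, \emph{Classification of finite Morse index solutions to the elliptic sine-Gordon equation in the plane}, Rev. Mat. Iberoam. 38 (2022), 355--432.

\bibitem{Maggi} F.~Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.

\bibitem{MN} F.~C. Marques and A.~Neves, \emph{Existence of infinitely many minimal hypersurfaces in positive Ricci curvature}, Invent. Math. 209 (2017), 577--616.

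\bibitem{MKZoll} J.~Marx-Kuo, \emph{The isospectral problem for $p$-widths: an application of Zoll metrics}, C. R. Math. Acad. Sci. Paris.

\bibitem{MKRP2} J.~Marx-Kuo, \emph{The $p$-widths of $\mathbb{RP}^2$}, Proc. Amer. Math. Soc.

\bibitem{MKHemi} J.~Marx-Kuo, \emph{The $p$-widths of the hemisphere}, arXiv:2603.17734.

\bibitem{Ostrand} P.~A. Ostrand, \emph{Dimension of metric spaces and Hilbert's problem 13}, Bull. Amer. Math. Soc. 71 (1965), 619--622.

\bibitem{Schrijver} A.~Schrijver, \emph{Circuits in graphs embedded on the torus}, Discrete Math. 106/107 (1992), 415--433.

\bibitem{Song} A.~Song, \emph{Existence of infinitely many minimal hypersurfaces in closed manifolds}, Ann. of Math. 197 (2023), 859--895.

\bibitem{Thurston} W.~P. Thurston, \emph{A norm for the homology of $3$-manifolds}, Mem. Amer. Math. Soc. 59 (1986), no. 339, 99--130.

\end{thebibliography}

\end{document}
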